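\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}

\title{Poisson statistics for the primes in a small residue class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We keep a residue $a$ and let the modulus $q$ vary. Under GRH we show that, for almost all $a$ in any interval whose length is a large power of $\log q$, the first primes in the progression $a\bmod q$ form a Poisson process. In particular the least of them is exponentially distributed. We also show unconditionally that the bias discovered by Fiorilli is negligible for almost all $a$.
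\end{abstract}

\maketitle

\section{Introduction}

A reduced class $a\bmod q$ should contain about $\lambda$ primes up to $\lambda\phi(q)\log q$, and Cram\'er's model predicts that
$$N(\lambda;q,a):=\#\{p\le \lambda\phi(q)\log q:\ p\equiv a\bmod q,\ p\ne a\}$$
follows a Poisson law. Fiorilli \cite{Fi} studied such counts with $a$ fixed and $q$ varying, and found that even their mean is sensitive to the arithmetic of $a$. We determine their whole distribution, for almost all $a$ in an extremely short range. Put
$$\mathcal Q_a:=\{Q<q\le 2Q:\ (q,a)=1\}.$$

\begin{theorem}\label{main}
Assume the Generalized Riemann Hypothesis for Dirichlet $L$-functions (GRH), and fix $\lambda,\epsilon>0$. There is a $B$ such that, for large $Q$ and every interval $I\subset[-Q,Q]$ of $|I|\ge(\log Q)^B$ integers, all but $\epsilon|I|$ of the $a\in I$ satisfy
$$\sum_{j\ge0}\left|\frac{\#\{q\in\mathcal Q_a:\ N(\lambda;q,a)=j\}}{|\mathcal Q_a|}-e^{-\lambda}\frac{\lambda^j}{j!}\right|\le\epsilon .$$
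\end{theorem}

\begin{remark}
Let $p(q,a)$ be the least prime $p\ne a$ congruent to $a\bmod q$. The term $j=0$ shows that, for most $a\le(\log Q)^B$, the inequality $p(q,a)>\lambda\phi(q)\log q$ holds for a proportion $e^{-\lambda}+O(\epsilon)$ of the moduli.
\end{remark}

\begin{remark}
A proof of GRH has recently been announced; see Liu's account \cite{Liu} of the construction of Alp\"oge. We keep GRH as a hypothesis. If that proof is granted, all our results are unconditional.
\end{remark}

\section{Past results}

Gallagher \cite{Ga} derived the Poisson law for primes in short intervals from the Hardy--Littlewood $k$-tuple conjecture. Assuming a uniform form of that conjecture, Leung \cite{Le} treated progressions, with $a$ running over all reduced classes modulo $q$.

The $k$-th factorial moment of $N(\lambda;q,a)$ counts primes of the form $a+r_1q,\dots,a+r_kq$, with $r_i\ll\log q$. For fixed $r_i$, and with both $a$ and $q$ in ranges of length $Q$, the asymptotic formula for such tuples is due to Green, Tao and Ziegler \cite{GT,GTZ}. The higher uniformity results of \cite{MRSTT} work in intervals of length $Q^{1/3+\epsilon}$. At polylogarithmic scales, Tao and Ziegler \cite{TZ} obtained lower bounds for progressions of primes, but not asymptotics.

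For a fixed residue, the first moment was evaluated in \cite{Fi,DF}. A recent preprint of Hughes \cite[Corollaries 13 and 37]{Hu}, building on work of OpenAI and of L\"u, Wang and Wu, gives $p(q,a)\le q(\log q)^{O(1)}$ for fixed $a$ and almost all $q$ coprime to $a$. It does not address the distribution at the scale $\phi(q)\log q$.

We avoid higher order uniformity of the primes. For bounded, pairwise uncorrelated random variables, most $k$-point correlations factor, by Bessel's inequality. This does not apply to the primes directly, since their normalized variance, about $\log Q$, is as large as the number of available $r$. We therefore replace them by bounded models. The transference tools come from \cite{GT,Go,RTTV,Zh,CFZ}, and their use at polylogarithmic scales from \cite{TZ}. The essential point is that one set of models serves all $k$-element subsets of $K$ linear forms, with a bound that does not depend on $K$.

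\section{Main results}

Theorem \ref{main} is the case $n=1$ of the following.

\begin{theorem}\label{process}
Assume GRH. Fix $\epsilon>0$ and $0=\lambda_0<\lambda_1<\dots<\lambda_n$. There is a $B$ such that, for large $Q$ and $I$ as in Theorem \ref{main}, all but $\epsilon|I|$ of the $a\in I$ have the following property. For $q$ uniform in $\mathcal Q_a$, the vector
$$\big(N(\lambda_i;q,a)-N(\lambda_{i-1};q,a)\big)_{1\le i\le n}$$
is within $\epsilon$, in total variation, of independent Poisson variables with means $\lambda_i-\lambda_{i-1}$.
\end{theorem}

Behind this lies the prime $k$-tuple conjecture for almost all systems $a+r_iq$ with coefficients of polylogarithmic size. Let $\mathfrak S(a;r_1,\dots,r_k):=\prod_p\beta_p$, where
$$\beta_p:=\Big(1-\frac1p\Big)^{-k}\,\frac1p\,\#\Big\{q\bmod p:\ p\nmid\prod_i(a+r_iq)\Big\}.$$

\begin{theorem}\label{tuples}
Assume GRH. Fix $k\ge1$ and $\epsilon>0$. There is a $B$ such that, for large $Q$, for $I$ as in Theorem \ref{main} and for $(\log Q)^{2/3}\le M\le(\log Q)^2$, the average of
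$$\Big|\frac1Q\sum_{Q<q\le2Q}\ \prod_{i=1}^k\Lambda(a+r_iq)-\mathfrak S(a;r_1,\dots,r_k)\Big|$$
over non-zero $a\in I$ and distinct $r_1,\dots,r_k\in[2,M]$ is at most $\epsilon$.
\end{theorem}

Finally we return to the mean. Fiorilli \cite[Section 7]{Fi} showed that his bias is small for a proportion of residues approaching $e^{-\gamma}$, and asked whether this proportion can be raised to $1$. It can. Let $\delta:=1-(1+\log\log2)/\log2=0.086\ldots$

\begin{theorem}\label{bias}
Fix $B>0$ and $0<\kappa<1/4$. Let $2\le M\le(\log x)^B$ be an integer and let $(\log M)^{-1/2}\le\eta\le1/100$. Unconditionally, for all but a proportion $O(\eta^\delta)$ of the integers $0<|a|\le x^\kappa$,
$$\frac{|a|M}{\phi(|a|)x}\sum_{\substack{q\le x/M\\(q,a)=1}}\Big(\psi(x;q,a)-\Lambda(a)-\frac{\psi(x)}{\phi(q)}\Big)\ll M^{-\eta}.$$
\end{theorem}

\section{Notation}

It suffices to prove Theorems \ref{process} and \ref{tuples} with $o(1)$ in place of $\epsilon$, along any sequence of pairs $(Q,I)$ with $Q\to\infty$ and $\log|I|/\log\log Q\to\infty$. Write $L:=\log Q$ and $A:=|I|$. Cutting $I$ into pieces, we may assume that $A\le Q^{1/10}$. Any fixed positive power of $A$ now exceeds any fixed power of $L$. We write $\E$ for an average, $[X]:=\{1,\dots,X\}$, and $c_d(n)$ for Ramanujan's sum.

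\begin{definition}
Let $w:=\log\log\log Q$ and $W:=\prod_{p\le w}p$, so that $W\le(\log L)^2$. For $n\ne0$ let $\sigma(n):=\sum_{p\mid n,\,p>w}1/p$. Let $f(n):=L\phi(W)/W$ if $n$ is a prime exceeding $\sqrt Q$, and $f(n):=0$ otherwise.
\end{definition}

We fix classes $a_0,q_0\bmod W$ with $(a_0,q_0,W)=1$, and a number $M\in[L^{2/3},L^2]$. All estimates are uniform in these. The symbol $\E_a$ refers to $a\in I$ with $a\equiv a_0\bmod W$, and $\E_q$ to $Q<q\le2Q$ with $q\equiv q_0\bmod W$. The set
$$\mathcal R:=\{2\le r\le M:\ (a_0+rq_0,W)=1\}$$
is periodic modulo $W$, with density $\phi(W)/(\rho W)$, where $\rho:=\prod_{p\mid(q_0,W)}(1-1/p)$.

We also fix integers $k\ge2$ and $K\ge k^2$, on which implied constants may depend.

\begin{definition}
For distinct $r_1,\dots,r_K\in\mathcal R$, put $r_0:=0$ and
$$D:=W\prod_{0\le i<j\le K}|r_i-r_j|\le L^{O(1)}.$$
The tuple $(r_1,\dots,r_K)$ is \emph{good} if $\sigma(D)\le w^{-1/2}$.
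\end{definition}

\begin{definition}
Let $m:=k2^{k+1}$ and $R:=Q^{1/(10m)}$. Fix a smooth real $\Phi$ supported in $[-1,1]$, with $\Phi(0)>0$ and $\int_0^\infty\Phi'^2=1$. Define
$$\nu(n):=\frac{\phi(W)}W\log R\,\Big(\sum_{d\mid n}\mu(d)\Phi\Big(\frac{\log d}{\log R}\Big)\Big)^2 .$$
\end{definition}

Then $f\le C\nu$, where $C\ge1$ depends only on $k$.

\section{Lemmas}

Let $D$ be a positive multiple of $W$. Call a random integer $\ell$ with $|\ell|\le Q^3$ \emph{$D$-spread} if $\mathbb P(d\mid\ell)\ll1/d+L^{-1/2}$ for all $d$ coprime to $D$. For example, $\ell=uy+v$ is $D$-spread if every prime factor of $u\neq0$ divides $D$, and $y$ is independent of $v$ and uniform in a progression of difference $1$ or $W$ with at least $L^{1/2}$ terms.

\begin{lemma}\label{spread}
If $\ell$ is a product of $O(1)$ $D$-spread integers and $c>0$ is fixed, then
$$\E\,1_{\ell\ne0}\big(e^{c(\sigma(D\ell)-\sigma(D))}-1\big)\ll1/w .$$
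\end{lemma}

\begin{proof}
By H\"older's inequality we may suppose that there is a single factor. The primes $p>L$ contribute $O(1/\log L)$ to $\sigma(\ell)$. For the others, $e^{c/p}\le1+c'/p$, so their contribution is
$$\ll\sum_{d>1}\frac{(c')^{\omega(d)}}d\Big(\frac1d+L^{-1/2}\Big)\ll\frac1w,$$
where $d$ runs over squarefree products of primes in $(w,L]$ not dividing $D$.
\end{proof}

The next lemma is the Goldston--Y{\i}ld{\i}r{\i}m estimate in the form of \cite[Appendix D]{GT}. We include the proof because our coefficients grow.

\begin{lemma}\label{sieve}
Let $l\le m$, and let $1\le u_j\le L^2$ and $|v_j|\le Q^2$ be integers with $(v_j,W)=1$, for $j\le l$. Let $V$ be the average of $\prod_j\nu(Wu_jt+v_j)$ over an interval of at least $Q^{1/2}$ integers $t$, and put $\Delta:=\prod_ju_j\prod_{i<j}(u_iv_j-u_jv_i)$. Then:
\begin{enumerate}
\item $V\ll L^{O(1)}$.
\item If $\Delta\ne0$, then $V\ll e^{O(\sigma(\Delta))}$.
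\item If moreover $\sigma(\Delta)=o(1)$ and all $(u_j,v_j)=1$, then $V=1+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e^y\Phi(y)=\int\Psi(\xi)e^{-iy\xi}\,d\xi$, with $\Psi$ rapidly decreasing. Put $z_j:=(1+i\xi_j)/\log R$ and $z_j':=(1+i\xi_j')/\log R$. Expand the squares and replace the average over $t$ by a complete one, at the cost $O(L^mR^{4m}Q^{-1/2})=o(1)$. This gives
$$V=\Big(\frac{\phi(W)}W\log R\Big)^l\int\prod_{p>w}E_p\ \prod_j\Psi(\xi_j)\Psi(\xi_j')\,d\xi_j\,d\xi_j'+o(1),$$
where
$$E_p:=\E_{t\bmod p}\prod_j\big(1-1_{p\mid Wu_jt+v_j}\,p^{-z_j}\big)\big(1-1_{p\mid Wu_jt+v_j}\,p^{-z_j'}\big).$$
We always have $|E_p|\le4^l$, and $E_p=1+O(p^{-1-1/\log R})$ if $p\nmid\prod u_j$. Hence $\prod E_p\ll L^{O(1)}$. This proves (1), and lets us truncate to $|\xi_j|,|\xi_j'|\le L^{1/2}$. In that range put
$$E_p^*:=\prod_j\frac{(1-p^{-1-z_j})(1-p^{-1-z_j'})}{1-p^{-1-z_j-z_j'}},\quad\text{so that}\quad\prod_{p>w}E_p^*\sim\Big(\frac W{\phi(W)}\Big)^l\prod_j\frac{z_jz_j'}{z_j+z_j'} .$$
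If $p\nmid\Delta$, the forms have distinct roots modulo $p$, and $E_p=E_p^*(1+O(p^{-2}))$. If $p\mid\Delta$ but $p$ divides no $(u_j,v_j)$, then $E_p=E_p^*(1+O(1/p))$. In the remaining case $p\le L^2$, so $|1-p^{-z_j}|,|1-p^{-z'_j}|\le1$ and $|E_p|\le1+O(1/p)$. This proves (2). It also proves (3), since
$$\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\Psi(\xi)\Psi(\xi')\,d\xi\,d\xi'=\int_0^\infty\Phi'^2=1 .\qedhere$$
\end{proof}

\begin{lemma}\label{forms}
Let $D$ come from a good tuple. In Lemma \ref{sieve}, let the $u_j$ divide $D$ and let the $v_j$ be random. Suppose that all $(u_j,v_j)=1$ with probability $1-o(1)$, and that each $u_iv_j-u_jv_i$ with $i\neq j$ is $D$-spread and vanishes with probability $O(A^{-1/5})$. Then $\E V=1+o(1)$.
\end{lemma}

\begin{proof}
The event $\Delta=0$ is negligible by Lemma \ref{sieve}(1). Off this event, Lemma \ref{spread} shows that $\sigma(\Delta)=o(1)$ with probability $1-o(1)$, and that $e^{O(\sigma(\Delta))}$ has bounded second moment. Now apply parts (2) and (3).
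\end{proof}

We turn to pairs of primes. For $D\le L^{O(1)}$ and $Y:=A^{1/8}$, put
$$\Lambda^\sharp(n):=\frac D{\phi(D)}1_{(n,D)=1}\sum_{\substack{d\le Y\\(d,D)=1}}\frac{\mu(d)}{\phi(d)}c_d(n)=\sum_{d\in\mathcal D}\frac{\mu(d)}{\phi(d)}c_d(n).$$
Here $\mathcal D\subset[1,DY]$ consists of the squarefree $d$ with $d/(d,D)\le Y$.

\begin{lemma}\label{arcs}
Assume GRH. If $\mathcal N\subset[Q,3QL^2]$ is an interval and $J$ is an arc of length at most $A^{-1/2}$, then
$$\int_J\Big|\sum_{n\in\mathcal N}(\Lambda-\Lambda^\sharp)(n)e(n\alpha)\Big|^2d\alpha\ll\frac{QL^6}Y .$$
\end{lemma}

\begin{proof}
We use the following consequence of GRH \cite[Lemma 1]{KPP}. For $\chi\bmod s$, with $s\le N$, and $1/N\le\eta\le1/2$,
\begin{equation}\label{kpp}
\int_{-\eta}^\eta\Big|\sum_{n\le N}\big(\Lambda(n)\chi(n)-1_{\chi=\chi_0}\big)e(n\beta)\Big|^2d\beta\ll\eta N(\log N)^4 .
\end{equation}
Let $P:=A^{1/4}$. By Dirichlet's theorem, $J$ lies within $\eta:=2/(sP)$ of a reduced fraction $b/s$ with $s\le P$. Put $U(\beta):=\sum_{n\in\mathcal N}e(n\beta)$. Expanding in characters, bounding the Gauss sums by $\sqrt s$ and using \eqref{kpp}, we get
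$$\int_{-\eta}^\eta\Big|\sum_{n\in\mathcal N}\Lambda(n)e\big(n(\tfrac bs+\beta)\big)-\frac{\mu(s)}{\phi(s)}U(\beta)\Big|^2d\beta\ll s\eta QL^6\ll\frac{QL^6}P .$$
Every other fraction with denominator in $\mathcal D$ is at distance at least $1/(sDY)\ge2\eta$ from $b/s$. Summing geometric series, the corresponding sum with $\Lambda^\sharp$ is therefore $1_{s\in\mathcal D}\,\mu(s)U(\beta)/\phi(s)+O(A)$. Finally, if $s\notin\mathcal D$ and $\mu(s)\ne0$, then $s>Y$, and $\phi(s)^{-2}\int_0^1|U|^2\ll QL^2/Y$.
\end{proof}

\begin{lemma}\label{pairs}
Assume GRH. For a good tuple and $T\subset[K]$ with $|T|\in\{1,2\}$,
$$\E_a\Big|\E_q\prod_{i\in T}f(a+r_iq)-1\Big|=o(1).$$
\end{lemma}

\begin{proof}
Suppose that $T=\{i\}$. If $(a,r_i)=1$, the Siegel--Walfisz theorem shows that the inner average is asymptotic to $r_i\phi(W)/\phi(r_iW)\sim1$. The other $a$ have proportion $O(\sigma(D))$, and for them it vanishes.

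Now consider two coefficients $r\neq r'$, and put $s:=r'-r$. We may replace $f$ by $\Lambda\phi(W)/W$. To replace $\Lambda$ by $\Lambda^\sharp$ in both factors, it is enough by symmetry to show that
\begin{equation}\label{flat}
\sum_{a\in I}b(a)\sum_{\substack{Q<q\le2Q\\q\equiv q_0\bmod W}}(\Lambda-\Lambda^\sharp)(a+rq)\,\Lambda^*(a+r'q)\ll AQL^{O(1)}Y^{-1/2}
\end{equation}
whenever $|b(a)|\le1$ and $\Lambda^*\in\{\Lambda,\Lambda^\sharp\}$.

Put $n=a+rq$ and $n'=a+r'q$, and fix $a_1\in I$. Replacing the range of $q$ by the condition $n\in\mathcal N:=(a_1+rQ,a_1+2rQ]$ affects $O(A)$ values of $q$ for each $a$, which is negligible. The triples $(a,n,n')$ are then characterized by $r'n-rn'=sa$ and $n'-n\equiv sq_0\bmod sW$. Detecting the congruence with additive characters, we bound the sum by
$$\max_\gamma\int_0^1|S_1(r'\theta-\gamma)\,S_2(\gamma-r\theta)\,S_3(-s\theta)|\,d\theta .$$
Here $S_1,S_2,S_3$ are the exponential sums with coefficients $\Lambda-\Lambda^\sharp$ on $\mathcal N$, $\Lambda^*$ on $[1,3QL^2]$, and $b$ on $I$.

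We have $\int_0^1|S_2|^2\ll QL^3$, using the large sieve if $\Lambda^*=\Lambda^\sharp$. Cut $[0,1]$ into $|s|A$ equal arcs $J$. The large sieve gives $\sum_J\max_{\theta\in J}|S_3(-s\theta)|^2\ll|s|A^2$, and Lemma \ref{arcs} gives $\int_J|S_1(r'\theta-\gamma)|^2d\theta\ll QL^6/Y$. Cauchy's inequality now yields \eqref{flat}.

For $d,d'$ coprime to $D$, the complete average of $c_d(a+rq)c_{d'}(a+r'q)$ over $q$ is $1_{d=d'}\,c_d(a)$. Since $DY^2\le A\le Q^{1/10}$, it follows that
$$\frac{\phi(W)^2}{W^2}\E_q\Lambda^\sharp(n)\Lambda^\sharp(n')=\Big(\frac{\phi(W)D}{W\phi(D)}\Big)^2\,\E_q1_{(nn',D)=1}\sum_{\substack{d\le Y\\(d,D)=1}}\frac{\mu^2(d)c_d(a)}{\phi(d)^2}+o(1).$$
The first factor is $1+o(1)$. The second is at most $1$, and its mean over $a$ is $1-O(\sigma(D))$. Since $|c_d(a)|\le(a,d)$, the third differs from $1$, in mean over $a$, by $O\big(\sum_{d>w}\tau(d)/\phi(d)^2\big)=o(1)$.
\end{proof}

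We need two combinatorial results. The first is the dense model theorem \cite{Go,RTTV}.

\begin{lemma}\label{dense}
For every $\epsilon>0$ there are $J\in\mathbb N$ and $\epsilon'>0$ with the following property. Let $\mathcal F$ be a family of $[-1,1]$-valued functions on a finite set, and let $0\le f\le\nu$ be functions on that set. If $|\E(\nu-1)F_1\cdots F_j|\le\epsilon'$ for all $0\le j\le J$ and $F_1,\dots,F_j\in\mathcal F$, then there is a $g$ with $0\le g\le1$ and $|\E(f-g)F|\le\epsilon$ for all $F\in\mathcal F$.
\end{lemma}

\begin{proof}
Otherwise, by the minimax theorem, some $F$ in the closed convex hull of $\pm\mathcal F$ has $\E(f-g)F>\epsilon$ for every $g$ with values in $[0,1]$. Taking $g=1_{F>0}$ gives $\E(\nu-1)\max(F,0)>\epsilon$. Approximating $\max(t,0)$ on $[-1,1]$ by a polynomial contradicts the hypothesis.
\end{proof}

For a function $G$ on $[X]^k$, let $\|G\|_\square:=\sup|\E_xG(x)\prod_{j}b_j(x)|$, where $b_j$ takes values in $[-1,1]$ and does not depend on $x_j$. The second result is the counting lemma of Conlon, Fox and Zhao \cite[Theorem 2.17]{CFZ}.

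\begin{lemma}\label{count}
For every $\epsilon>0$ there is an $\epsilon'>0$, depending also on $k$, with the following property. For $0\le i\le k$, let $0\le f_i\le\nu_i$ and $0\le g_i\le1$ be functions of $x_{-i}=(x_j)_{j\ne i}\in[X]^k$, with $\|f_i-g_i\|_\square\le\epsilon'$. Suppose that for all exponents $e_{i,\omega}\in\{0,1\}$,
\begin{equation}\label{lfc}
\E_{x^{(0)},x^{(1)}\in[X]^{k+1}}\prod_{i=0}^k\ \prod_{\omega\in\{0,1\}^{\{0,\dots,k\}\setminus\{i\}}}\nu_i\big((x_j^{(\omega_j)})_{j\ne i}\big)^{e_{i,\omega}}
\end{equation}
is within $\epsilon'$ of $1$. Then $\big|\E_x\big(\prod_if_i-\prod_ig_i\big)\big|\le\epsilon$.
\end{lemma}

\section{Further results and proofs}

We begin with the construction of the bounded models, which does not use GRH.

\begin{proposition}\label{model}
For a good tuple there are functions $g_1,\dots,g_K:\mathbb Z\to[0,C]$ such that, for every $T\subset[K]$ with $|T|\le k$,
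$$\E_a\Big|\E_q\Big(\prod_{i\in T}f(a+r_iq)-\prod_{i\in T}g_i(a+r_iq)\Big)\Big|=o(1).$$
\end{proposition}

\begin{proof}
Let $X:=\lfloor A^{1/2}\rfloor$ and $H:=\lfloor A^{1/4}\rfloor$. For a set $S\subset\{0,\dots,K\}$ of size $k+1$ containing $0$, and $i\in S$, put
$$\ell_{S,i}(x):=W\sum_{j\in S\setminus\{i\}}(r_i-r_j)x_j\qquad(x_j\in[X]).$$

\emph{Step 1: the models.} Fix $i\in[K]$. Let $\mathcal N$ be the set of $n\equiv a_0+r_iq_0\bmod W$ in $(\min I+r_iQ,\ \max I+2r_iQ]$. We claim that there is a $g_i:\mathbb Z\to[0,C]$ such that, for every $S\ni i$,
\begin{equation}\label{cut}
\E_{n\in\mathcal N}\big\|(f-g_i)(n+\ell_{S,i}(\cdot))\big\|_\square=o(1).
\end{equation}
Let $\mathcal F$ consist of all functions
$$F(n)=\E_x B_{n-\ell_{S,i}(x)}(x).$$
Here $S\ni i$ is arbitrary, and each $B_n$ is a product over $j\in S\setminus\{i\}$ of $[-1,1]$-valued functions on $\mathbb Z^{k}$, the $j$-th being independent of $x_j$. The set $\mathcal N$ is almost invariant under translation by $\ell_{S,i}(x)$. So for any $g_i$ with values in $[0,C]$, the left side of \eqref{cut} is at most $\sup_{F\in\mathcal F}|\E_n(f-g_i)(n)F(n)|+o(1)$. By Lemma \ref{dense}, applied to $f/C$, it therefore suffices to show that for each fixed $J\geq0$,
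\begin{equation}\label{prod}
\E_{n\in\mathcal N}(\nu(n)-1)F_1(n)\cdots F_J(n)=o(1)\qquad(F_1,\dots,F_J\in\mathcal F).
\end{equation}

Take $F\in\mathcal F$, label the $k$ elements of $S\setminus\{i\}$ by $1,\dots,k$, and let $h\in[H]^k$. The numbers $h_j^*:=Dh_j/(W(r_i-r_j))$ are integers. Substituting $x\mapsto x+h^*$ gives
$$F\big(n+D(h_1+\dots+h_k)\big)=\E_xB_{n-\ell_{S,i}(x)}(x+h^*)+O(DH/X).$$
For fixed $n$, the main term is an average of products of $k$ functions of $h$ bounded by $1$, the $j$-th being independent of $h_j$. This property passes to the product $F_1\cdots F_J$, even when the factors come from different sets $S$.

In \eqref{prod}, translate $n$ by $D(h_1+\dots+h_k)$, average over $h$, and apply Cauchy's inequality $k$ times. The errors are $o(1)$, since $\nu\ll LR^2$ and $\E_n\nu(n)\ll1$. Up to $o(1)$, the $2^k$-th power of the left side of \eqref{prod} is thus at most
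$$\E_{h^{(0)},h^{(1)}\in[H]^k}\ \E_{n\in\mathcal N}\prod_{\omega\in\{0,1\}^k}(\nu-1)\Big(n+D\sum_jh_j^{(\omega_j)}\Big).$$
On expanding the product, each term is $\pm1+o(1)$ by Lemma \ref{forms} with all $u_j=1$, and the main terms cancel. This proves \eqref{prod} and \eqref{cut}.

Each $n\in\mathcal N$ has at most $A/(Wr_i)+1$ representations as $a+r_iq$, and $|\mathcal N|\sim r_iQ/W$. Hence \eqref{cut} also holds with $n=a+r_iq$, on average over $a$ and $q$.

\emph{Step 2: counting.} It suffices to show, uniformly in $E\subset\mathbb Z$, that
\begin{equation}\label{E}
\E_a\E_q\,1_E(a)\Big(\prod_{i\in T}f(a+r_iq)-\prod_{i\in T}g_i(a+r_iq)\Big)=o(1).
\end{equation}
Choose $S\supset T\cup\{0\}$ of size $k+1$. Translate $(a,q)$ by $\big(-W\sum_{j\in S}r_jx_j,\ W\sum_{j\in S}x_j\big)$ and average over $x\in[X]^S$. The error is $O(L^{O(1)}X/A)=o(1)$. For $i\in S$, the form $a+r_iq$ becomes
$$n_i(x):=a+r_iq+\ell_{S,i}(x),$$
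which does not depend on $x_i$.

For each $(a,q)$ we apply Lemma \ref{count}, indexed by $S$. For $i\in T$ we take the functions $f(n_i)/C$ and $g_i(n_i)/C$, with majorant $\nu(n_i)$. For $i=0$ both functions are $1_E(n_0)$, and for the remaining $i$ both are $1$; in these cases the majorant is $1$. By Step 1, the cut norms are $o(1)$ for almost all $(a,q)$.

Let $Z(a,q)$ be one of the averages \eqref{lfc}. Both $Z$ and $Z^2$ are averages, over at most four copies of $x$, of products of at most $m$ values of $\nu$. Writing $q=q_0+Wt$, the arguments have the form $Wut+v$, with $u=r_i$ and $v=a+r_iq_0+\ell_{S,i}(x^{(\omega)})$. We check the hypotheses of Lemma \ref{forms}.
\begin{itemize}
\item We have $(v,W)=1$, and averaging over $a$ gives $\mathbb P((u,v)>1)\ll\sigma(D)$.
\item For two forms with indices $i\ne i'$, the number $uv'-u'v$ is linear in $a$, with coefficient $r_i-r_{i'}$.
\item For two different forms with the same index $i$, it is linear in some copy of some $x_j$, with coefficient $\pm Wr_i(r_i-r_j)$.
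\end{itemize}
In both of the last two cases, $uv'-u'v$ is $D$-spread and vanishes with probability $O(1/X)$. Hence $\E Z$ and $\E Z^2$ are both $1+o(1)$, and $Z=1+o(1)$ for almost all $(a,q)$.

Lemma \ref{count} now shows that the average over $x$ in the translated form of \eqref{E} is $o(1)$ for almost all $(a,q)$. For every $(a,q)$ it is $\ll1+\E_x\prod_{i\in T}\nu(n_i(x))$. The last average is one of the $Z$, so it has bounded second moment, and the exceptional $(a,q)$ contribute $o(1)$.
\end{proof}

The next proposition contains the main argument.

\begin{proposition}\label{key}
Assume GRH. For $1\le l\le k$, the average of
$$\mathcal E(r_1,\dots,r_l):=\E_a\Big|\E_q\prod_{i\le l}f(a+r_iq)-1\Big|$$
over distinct $r_1,\dots,r_l\in\mathcal R$ is $o(1)$.
\end{proposition}

\begin{proof}
Fix a good tuple and put $G_i:=g_i(a+r_iq)-1$, so that $|G_i|\le C$. By Lemma \ref{pairs} and Proposition \ref{model}, the quantity
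$$\eta(a):=\max_{i\ne j}|\E_qG_iG_j|$$
satisfies $\E_a\eta(a)=o(1)$. Let $\Gamma(q)$ be any real function bounded by $C^k$. For suitable signs,
$$\frac1K\sum_{i\le K}|\E_qG_i\Gamma|=\E_q\,\Gamma\cdot\frac1K\sum_{i\le K}\pm G_i\le C^k\Big(\frac{C^2}K+\eta(a)\Big)^{1/2}.$$
Apply this to each term of the identity
$$\prod_{j\le l}(1+G_{i_j})-1=\sum_{j\le l}G_{i_j}\prod_{j'<j}(1+G_{i_{j'}}),$$
averaging first over $i_j$. We obtain
$$\E_{i_1,\dots,i_l\in[K]}\ \E_a\Big|\E_q\prod_{j\le l}g_{i_j}(a+r_{i_j}q)-1\Big|\le kC^{k+1}K^{-1/2}+o(1).$$
At least half of the index tuples have distinct entries, as $K\ge k^2$. By Proposition \ref{model}, the average of $\mathcal E(r_{i_1},\dots,r_{i_l})$ over distinct indices is therefore at most $2kC^{k+1}K^{-1/2}+o(1)$.

Now choose the distinct $r_1,\dots,r_K\in\mathcal R$ at random. Each $r_i-r_j$ is $W$-spread, so $\E(e^{c\sigma(D)}-1)\ll1/w$ for fixed $c$, by Lemma \ref{spread}. In particular the tuple is good with probability $1-o(1)$. For any tuple we have
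$$\mathcal E(r_{i_1},\dots,r_{i_l})\ll1+\E_a1_{a\neq0}\,e^{O(\sigma(Da))}\ll e^{O(\sigma(D))},$$
by $f\le C\nu$ and Lemmas \ref{sieve} and \ref{spread}; the value $a=0$ is negligible by Lemma \ref{sieve}(1). Cauchy's inequality shows that the tuples which are not good contribute $o(1)$.

The average in the proposition is thus at most $2kC^{k+1}K^{-1/2}+o(1)$. Since $C$ does not depend on $K$, we may let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{process}]
Fix $a_0,q_0$ and take $M=(\lambda_n+1)\rho L$. Let $N_i$ be the number of $r\in\mathcal R$ in $(\lambda_{i-1}\rho L,\lambda_i\rho L]$ for which $a+rq$ is prime. This interval contains $\sim(\lambda_i-\lambda_{i-1})L\phi(W)/W$ elements of $\mathcal R$. By Proposition \ref{key}, for any fixed $k_1,\dots,k_n$,
$$\E_a\Big|\E_q\prod_{i}N_i(N_i-1)\cdots(N_i-k_i+1)-\prod_i(\lambda_i-\lambda_{i-1})^{k_i}\Big|=o(1).$$
By the method of moments, the law of $(N_i)$ as $q$ varies is within $o(1)$ of the required Poisson law, for almost all $a$.

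We compare $(N_i)$ with the vector in the theorem. Since $\E_q\sigma(q)\ll1/w$, almost all $q$ have $\phi(q)\sim\rho q$. For these $q$ and for $r\le M$,
$$\frac{a+rq}{\phi(q)\log q}=\frac r{\rho L}+o(1).$$
Fix a small $\eta>0$. Apart from $o(1)$ of the $q$, the two vectors agree unless $a+q$ is prime, or $a+rq$ is prime for some $r\in\mathcal R$ with $r/(\rho L)$ within $\eta$ of some $\lambda_i$. The first event has probability $o(1)$. The second has probability $O(\eta)+o(1)$, by Proposition \ref{key} with $l=1$. We let $\eta\to0$.

Averaging over $q_0$, we obtain the theorem with the condition $(q,a,W)=1$ in place of $(q,a)=1$. The two conditions differ for $O(Q\sigma(a))$ moduli, and $\sigma(a)$ has mean $o(1)$ on $I\setminus\{0\}$. Finally $|\mathcal Q_a|\gg Q\phi(|a|)/|a|$, and $|a|/\phi(|a|)$ has bounded mean on $I\setminus\{0\}$. So the change is negligible for almost all $a$.
\end{proof}

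\begin{proof}[Proof of Theorem \ref{tuples}]
Split $a$ and $q$ into classes $a_0,q_0\bmod W$, and discard proper prime powers. A pair of classes contributes only if $(a_0,q_0,W)=1$ and all $r_i\in\mathcal R$. The latter holds for a proportion $\sim(\phi(W)/(\rho W))^k$ of the tuples, and then $\prod\Lambda$ may be replaced by $(1+o(1))(W/\phi(W))^k\prod f$. The mean of $\rho^{-k}$ over $q_0$ is bounded. Proposition \ref{key} therefore gives the theorem with $\prod_{p\le w}\beta_p$ in place of $\mathfrak S$.

Let $\Delta:=a\prod r_i\prod_{i<j}(r_i-r_j)$. If $p\nmid\Delta$ then $\beta_p=1+O(p^{-2})$. If $p\mid\Delta$ then $\beta_p=1+O(1/p)$, unless $p$ divides some $(a,r_i)$, in which case $\beta_p=0$. Hence $\prod_{p\le w}\beta_p$ has bounded mean square. By Lemma \ref{spread}, $\prod_{p>w}\beta_p\to1$ in mean square, and Cauchy's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bias}]
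For $\Re z>1$ put
$$\mathcal Z_a(z):=\sum_{(r,a)=1}\frac{r^{1-z}}{\phi(r)}=\zeta(z)\zeta(z+1)P_a(z)\prod_{p\mid a}(1-p^{-z}),$$
where
$$P_a(z):=\prod_{p\mid a}(1-p^{-1-z})\prod_{p\nmid a}\Big(1+\frac{p^{-z}-p^{-2z}}{p(p-1)}\Big).$$
The function $P_a$ is holomorphic for $\Re z>-1/2$. For $\Re z\ge-1/4$ it is $\ll\Pi(a):=\prod_{p\mid a}(1+p^{-3/4})$.

By \cite[Proposition 6.1]{Fi}, together with the residue computation in \cite[Lemma 5.9]{Fi}, the left side in the theorem equals
$$\frac{|a|}{\phi(|a|)}\Big(\operatorname*{Res}_{z=1}\frac{\mathcal Z_a(z)M^z}{z(z-1)}-\sum_{\substack{r\le M\\(r,a)=1}}\frac{M-r}{\phi(r)}\Big)+O\Big(\frac{2^{\omega(a)}M}{(\log x)^{2B+2}}\Big).$$
The error term is $O(1/M)$ outside a proportion $O(1/\log x)$ of the $a$. By Perron's formula, the main term is
$$-\frac{|a|}{\phi(|a|)}\cdot\frac1{2\pi i}\int_{(1/4)}\frac{\mathcal Z_a(z)M^z}{z(z-1)}\,dz .$$

Suppose that $\omega(a)\ge2$, and let $p_1<p_2$ be the two least prime factors of $a$. Write
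$$\prod_{p\mid a}(1-p^{-z})=(1-p_1^{-z})(1-p_2^{-z})\sum_{\substack{d\mid a\\(d,p_1p_2)=1}}\frac{\mu(d)}{d^z}.$$
The first two factors cancel the double pole of $\zeta(z+1)/z$ at $z=0$. For the terms $d\le M$ we may thus move the contour to $\Re z=-1/4$. The integrals converge absolutely by the convexity bound for $\zeta$. The main term is therefore
\begin{equation}\label{div}
\ll p_2^{1/2}\,\Pi(a)^2\sum_{d\mid a}\min(d/M,M/d)^{1/4}.
\end{equation}

Put $y:=M^{32\eta}$. We discard four sets of $a$.
\begin{itemize}
\item Those with a divisor in $(M/y,My]$. Ford \cite[Theorem 1]{Fo} showed that the integers up to $X$ with a divisor in $(v,v^{1+u}]$ have proportion $\ll u^\delta$, when $100\le v\le\sqrt X$ and $2\le v^u\le v$. So our proportion is $O(\eta^\delta)$.
\item Those with fewer than two prime factors up to $y^{1/8}$. By the sieve, their proportion is $O(\log\log y/\log y)$.
\item Those with $\Pi(a)^2>y^{1/32}$. As $\Pi(a)^2$ has bounded mean, their proportion is $O(y^{-1/32})$.
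\item Those for which the divisors outside $(M/y,My]$ contribute more than $y^{-1/8}$ to the sum in \eqref{div}. This contribution has mean $O(y^{-1/4})$, so their proportion is $O(y^{-1/8})$.
\end{itemize}
All these proportions are $O(\eta^\delta)$. For the remaining $a$, \eqref{div} is $\ll y^{1/16+1/32-1/8}=M^{-\eta}$.
\end{proof}

\section{Concluding remarks}

\begin{remark}
GRH enters only through \eqref{kpp}, and only to handle pairs of primes. Everything concerning three or more primes is deduced from Lemma \ref{pairs} by sieve and combinatorial arguments.
\end{remark}

\begin{remark}
We do not obtain Theorem \ref{main} for any single prescribed residue, such as $a=1$, and we obtain no rate of convergence. The exponent $B$ depends on $\epsilon$, because the step $D$ grows with $K$. It would be interesting to find one $B$ that works for all $\epsilon$.
\end{remark}

\begin{remark}
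The proof of Theorem \ref{bias} traces the bias of a typical large residue to its divisors near $M$. A similar mechanism governs the truncated M\"obius divisor sums studied in \cite{BDT}.
\end{remark}

\end{document}
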